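# The critical time for two-time uniqueness of Schrödinger evolutions on symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast a solution of a Schrödinger equation with a potential can decay at two times, on every Riemannian symmetric space of noncompact type and on $\mathbb R^n$. Every pair of convex decay rates has a critical time. It does not depend on the space, and it equals the critical time of a one-sided uncertainty principle for the Fourier transform on the line. We deduce Beurling, Hardy and Morgan theorems with potentials, all with optimal constants. The Morgan constant differs from the free one. We also show that mere boundedness of the potential does not give uniqueness, even for solutions that are compactly supported at both times.

## 1. Introduction

Let $X$ be a Riemannian symmetric space of noncompact type, a Euclidean space, or a product of the two. Let $n=\dim X$, and let $r$ be the distance to a base point $o$. We consider solutions $u\in C([0,T];L^2(X))$ of

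$$\partial_tu=i(\Delta+V(t,x))u,\tag{1}$$

where $V$ is bounded and complex valued.

### Known results

For $V=0$, Pasquale and Sundari [PS], extending work of Chanillo [Ch], proved that a Beurling condition with kernel $e^{r(x)r(y)/2T}$ forces $u=0$. They deduced uniqueness theorems of Gelfand–Shilov and Hardy type. Their proof uses the Radon transform and does not allow a potential. With potentials, the best results I know of are the following.

* **Hardy's theorem on $\mathbb R^n$.** Escauriaza, Kenig, Ponce and Vega [EKPV1, EKPV2] proved that $u=0$ if $e^{\alpha r^2}u(0),e^{\beta r^2}u(T)\in L^2$ and $16\alpha\beta T^2>1$, for two classes of potentials. This fails at equality [EKPV2], even for real compactly supported potentials [FS].
* **Morgan's theorem on $\mathbb R^n$.** Let $1<p<2$ and $1/p+1/q=1$. For the weights $e^{(\alpha r)^p/p}$ and $e^{(\beta r)^q/q}$, uniqueness holds when $T\alpha\beta$ exceeds an unspecified constant [EKPV3]; see [HW] for magnetic fields. For the free equation on $\mathbb R$, the threshold is $2T\alpha\beta=|\cos(\pi p/2)|^{1/p}$ (Morgan; see [BDJ]). The limiting Paley–Wiener case is in [KPV2].
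* **Curved spaces.** Miao, Song and Zhou [MSZ] proved Hardy's theorem on real hyperbolic space for bounded time-independent potentials, with $T=1$ and $\alpha=\beta>1/2$. This is twice the free threshold. They ask how geometry influences the uncertainty principle.

### New results

Call $V$ **admissible** if $V=V_1+V_2$, with $V_1,V_2$ bounded and complex valued, and one of the following holds.

* **(I)** $V_1$ is uniformly continuous in $x$, uniformly in $t$, and $\int_0^T\|V_2(t)\|_{L^\infty(r>R)}\,dt\to0$ as $R\to\infty$.
* **(II)** $V_1$ is independent of $t$, and $e^{\delta r}V_2$ is bounded for some $\delta>0$.

This includes both classes of [EKPV2] and the potentials of [MSZ].

A **weight** is a convex function $A:[0,\infty)\to[0,\infty)$ with $A(0)=0$ and $A\not\equiv0$. We write $A^*(\lambda)=\sup_{x\ge0}(\lambda x-A(x))$ and $\hat f(\xi)=(2\pi)^{-1/2}\int f(x)e^{-ix\xi}dx$.

For weights $A,B$, let $T_*(A,B)\in[0,\infty]$ be the supremum of the $\tau>0$ for which some nonzero $f\in L^2(\mathbb R)$ satisfies

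$$\int_0^\infty|f(x)|^2e^{2A(x)}dx+\int_0^\infty|\hat f(\xi)|^2e^{2B(2\tau\xi)}d\xi<\infty.\tag{2}$$

No decay is required on the negative half-lines.

**Theorem A.** *Let $A,B$ be any weights, and consider the condition*

$$e^{A(r)}u(0)\in L^2(X),\qquad e^{B(r)}u(T)\in L^2(X).\tag{3}$$

*(a) If $T>T_*(A,B)$ and $V$ is admissible, then (1) and (3) imply $u=0$.*

*(b) If $T<T_*(A,B)$, then (1) and (3) have a nonzero solution for some smooth admissible $V$. Outside the unit ball this $V$ is real and independent of $t$, and for $X=\mathbb R$ it vanishes there.*

Thus the threshold does not depend on dimension, rank or curvature. It can be computed in the classical cases.

**Theorem B.** *Let $V$ be admissible and let $u$ solve (1).*

*(i) (Beurling.) If $\kappa>1/(2T)$ and*
$$\iint_{X\times X}|u(0,x)|^2|u(T,y)|^2e^{2\kappa r(x)r(y)}dx\,dy<\infty,$$
*then $u=0$. The constant $1/(2T)$ is optimal on every $X$.*

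*(ii) (Hardy–Morgan.) Let $1<p<\infty$, $1/p+1/q=1$, $A(x)=(\alpha x)^p/p$ and $B(x)=(\beta x)^q/q$. Then*
$$T_*(A,B)=\frac{\sin(\pi/p)}{2\alpha\beta}.$$
*In particular, $u=0$ if $e^{\alpha r^2}u(0),e^{\beta r^2}u(T)\in L^2$ and $16\alpha\beta T^2>1$.*

*(iii) (Paley–Wiener.) If $u(0)$ has compact support and $e^{\varepsilon r}u(T)\in L^2$ for some $\varepsilon>0$, then $u=0$.*

To my knowledge, Theorem A, part (i), and the optimal Morgan constant with potentials are new even on $\mathbb R$. For the Fourier transform on half-lines, the constant $\sin(\pi/p)$ goes back to Nazarov [Na]; we prove what we need.

A compactly supported potential can change the Morgan threshold. For $p=4/3$ on $\mathbb R$, the critical value of $2T\alpha\beta$ rises from $2^{-3/4}$ to $2^{-1/2}$.

Some assumption on $V$ beyond boundedness is necessary.

**Theorem C.** *On $[0,1]\times\mathbb R^n$ there are a bounded complex potential $V$ and a nonzero solution of (1) such that $u(0)$ and $u(1)$ both have compact support.*

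We make no claim at $T=T_*$. Part (i) is an $L^2$ statement with a strict inequality, so for $V=0$ it does not contain the $L^1$ endpoint theorem of [PS]. With potentials the strict inequality is needed on $\mathbb R^n$, by the example in [EKPV2].

### Method

Take $T=1$ and consider
$$\Theta(\lambda,\mu)=\log\Big\|e^{(\lambda+\mu)r}\,u\Big(\frac{\mu}{\lambda+\mu}\Big)\Big\|.$$
Logarithmic convexity in the style of [EKPV1] says that $\Theta$ is almost convex. We show that Heisenberg's inequality, in the Robertson–Schrödinger form, improves this to $\det D^2\Theta\ge4$, up to errors that can be averaged away. A partial Legendre transform then gives a subharmonic function, which plays the role of $\log|\hat f|$.

## 2. Preliminaries

Norms and inner products are those of $L^2(X)$, linear in the first slot. By Gronwall's inequality, a nonzero solution is nonzero at every time.

Rescaling the metric reduces all uniqueness statements to $T=1$, and we assume $T=1$ when proving them. The time reversal $u(t)\mapsto\overline{u(1-t)}$ preserves admissibility. Also $T_*(A,B)=T_*(B,A)$: replace $f(x)$ in (2) by $\overline{\hat f(x/2\tau)}$.

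### Geometry

We use standard formulas from [He]. Let $\mathfrak a$ be the tangent space at $o$ of a maximal flat. Let $\alpha_1,\dots,\alpha_d$ be the positive roots, repeated according to multiplicity. Write $dx=J\,dr\,d\omega$ in geodesic polar coordinates. The function $r$ is convex because the curvature is nonpositive.

**Lemma 1.** *For every $\delta>0$, the functions $\Delta r$, $|\nabla\Delta r|$, $\Delta^2r$, $|\nabla\log J|$ and $\Delta\log J$ are bounded on $\{r\ge\delta\}$.*

*Proof.* In terms of the Cartan coordinate $y\in\mathfrak a$,
$$r=|y|,\qquad J=|y|^{n-1}\prod_j\frac{\sinh\alpha_j(y)}{\alpha_j(y)},\qquad \Delta r=\frac{n-1+\sum_j\big(\alpha_j(y)\coth\alpha_j(y)-1\big)}{|y|}.$$
So $\Delta r$ is bounded for $r\ge\delta$. Let $\psi$ be $\Delta r$ or $\log J$. It is Weyl invariant, and its first and second $y$-derivatives are bounded on $|y|\ge\delta/2$. We have $|\nabla\psi|=|\nabla_y\psi|$ and
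$$\Delta\psi=\Delta_y\psi+\sum_j\coth\alpha_j(y)\,\partial_{\alpha_j}\psi.$$
By Weyl invariance, $\partial_{\alpha_j}\psi$ vanishes where $\alpha_j=0$. Hence $|\partial_{\alpha_j}\psi|\le C\min(1,|\alpha_j(y)|)$ on $|y|\ge\delta$, and $\Delta\psi$ is bounded. ∎

Fix a nonzero solution $u$ with admissible $V$. By compactness of $u([0,1])$ in $L^2$, there is $\delta_1>0$ with
$$\inf_t\|u(t)\|_{L^2(r>3\delta_1)}>0.\tag{4}$$
Mollifying $(r-\delta_1)_+$ in the variable $r$ gives a smooth convex function $\rho$ on $X$ with $0\le\rho\le r$, $|\nabla\rho|\le1$, and $\rho=r-\delta_1$ for $r\ge2\delta_1$. By Lemma 1, $\Delta\rho$, $\nabla\Delta\rho$ and $\Delta^2\rho$ are bounded. So is $\nabla^2\rho$, since it is nonnegative with bounded trace.

### Regularization

Let $\psi$ be real and $L$-Lipschitz, let $W=W(x)$ be bounded, and let $\operatorname{Re}z>0$. Davies' weighted energy estimate gives
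$$\|e^\psi e^{z(\Delta+W)}e^{-\psi}\|\le\exp\big(L^2|z|^2/\operatorname{Re}z+|z|\,\|W\|_\infty\big).\tag{5}$$
To see this for bounded $\psi$, differentiate the weighted norm along the ray through $z$ and complete the square in the gradient. The general case follows by truncation. By Cauchy's formula, $e^\psi\Delta^ke^{z\Delta}e^{-\psi}$ is also bounded for every $k$.

We use exponents $\varphi=\phi(\rho/\ell(t))$, where $\ell>0$ is affine and $\phi$ has bounded derivatives of orders $1$ to $4$. Let $v\in C_tL^2$ be nonzero at every time, and put $g=\partial_tv-i\Delta v$. Suppose that
$$e^{\varphi+\varepsilon\rho}v,\ e^{\varphi+\varepsilon\rho}g\in L^\infty_tL^2\ \text{ for some }\varepsilon>0,\qquad \|e^\varphi g\|\le M\|e^\varphi v\|.\tag{6}$$
Put $v_j=e^{\Delta/j}v$. By (5), $e^\varphi v_j\to e^\varphi v$ in $L^2$, uniformly in $t$. For large $j$, the function $v_j$ satisfies (6) with $2M$ in place of $M$. Moreover, $v_j$ and $\partial_tv_j$, together with their gradients and Laplacians, lie in $e^{-\varphi-\varepsilon\rho}L^\infty_tL^2$.

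We call functions with this last property *regular*. For them the following computations are justified.

### The basic identities

We have
$$\partial_t(e^\varphi v)=\big(S+i\Delta+i|\nabla\varphi|^2\big)(e^\varphi v)+e^\varphi g,\qquad S=\varphi_t-i(2\nabla\varphi\cdot\nabla+\Delta\varphi),\tag{7}$$
and $S$ is symmetric. For regular $v$, put
$$f=\frac{e^\varphi v}{\|e^\varphi v\|},\qquad h=\frac{e^\varphi g}{\|e^\varphi v\|},\qquad s=\langle Sf,f\rangle,\qquad b=(S-s)f.$$
Differentiation, as in [EKPV1], gives
$$\partial_t\log\|e^\varphi v\|=s+\operatorname{Re}\langle h,f\rangle,\qquad \partial_ts=2\|b\|^2+2\operatorname{Re}\langle h,b\rangle+\mathcal C,\tag{8}$$
where $\mathcal C=\langle(S_t+[S,i\Delta+i|\nabla\varphi|^2])f,f\rangle$. Integration by parts gives the virial identity
$$\mathcal C=\int\varphi_{tt}|f|^2+4\nabla\varphi_t\cdot\operatorname{Im}(\bar f\nabla f)+4\nabla^2\varphi(\nabla f,\nabla\bar f)+\big(4\nabla^2\varphi(\nabla\varphi,\nabla\varphi)-\Delta^2\varphi\big)|f|^2.\tag{9}$$

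## 3. Decay at intermediate times

**Lemma 2.** *Given $\ell$, $M$ and $\delta\in(0,1]$, there are $\varepsilon_0,C>0$ with the following property. If $\delta\le\phi'\le1$, $|\phi^{(k)}|\le\varepsilon_0$ for $k=2,3,4$, and (6) holds on $[0,1]$, then*
$$\sup_{0\le t\le1}\|e^\varphi v\|\le C\max_{t=0,1}\|e^\varphi v\|.$$

*Proof.* We may assume that $v$ is regular. Put $y=\rho/\ell$ and $Zf=y_tf-2i\nabla y\cdot\nabla f$. Then $Sf=\phi'Zf-i(\Delta\varphi)f$. Since $y_{tt}=-2(\ell'/\ell)y_t$ and $\nabla y_t=-(\ell'/\ell)\nabla y$, formula (9) becomes
$$\mathcal C=\int\phi''|Zf|^2+4\int\phi'\,\nabla^2y(\nabla f,\nabla\bar f)-2\frac{\ell'}{\ell}s+O(1).$$
The second integral is nonnegative. The first is at least $-2\varepsilon_0\delta^{-2}(\|b\|^2+s^2+C)$. For $\varepsilon_0\le\delta^2/2$, (8) therefore gives
$$(\ell^2s)'\ge-C_1\varepsilon_0(\ell^2s)^2-C_1,$$
with $C_1$ independent of $\varepsilon_0$. Take also $\varepsilon_0\le(3C_1)^{-2}$. Then $(\ell^2s)'\ge-2C_1$ wherever $|\ell^2s|\le3C_1$.

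If $s(t_0)\ge0$, it follows that $\ell^2s\ge-2C_1$ on $[t_0,1]$. If $s(t_0)\le0$, it follows that $\ell^2s\le2C_1$ on $[0,t_0]$. Integrate the first identity in (8) over the corresponding interval. ∎

The next lemma is the only place where admissibility, rather than boundedness, is used.

**Lemma 3.** *If $e^{\delta_0r}u(0),e^{\delta_0r}u(1)\in L^2$ for some $\delta_0>0$, then $\sup_t\|e^{\delta r}u(t)\|<\infty$ for some $\delta>0$.*

*Proof in case (II).* Put $H=\Delta+V_1$ and
$$v(t)=e^{H/j}u(t)=e^{(1/j+it)H}u(0)+i\int_0^te^{(1/j+i(t-t'))H}(V_2u)(t')\,dt'.$$
Choose $\delta\le\delta_0/2$ such that $e^{2\delta r}V_2$ is bounded. By (5), $e^{2\delta\rho}v\in L^\infty_tL^2$.

The source term of $v$ is $g=iV_1v+ie^{H/j}V_2u$. For large $j$, $\|v(t)\|$ is bounded below uniformly in $t$ and $j$. Hence (6) holds for $\varphi=\delta\rho$, with $M$ independent of $j$. Apply Lemma 2 with $\phi(y)=y$ and $\ell=1/\delta$, bound the endpoint norms by (5), and let $j\to\infty$.

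*Proof in case (I).* Following [KPV1], we estimate outgoing waves forward in time and incoming waves backward in time. The hyperbolic tangent used below is a device from positive commutator theory; compare [So].

Let $\varepsilon>0$ and $M=\|V_1\|_\infty$. By mollifying $V_1$ in $x$, write $V=W+W'$, where $|W|\le M$, $W$ is $L$-Lipschitz in $x$, and $\int_0^1\|W'\|_{L^\infty(r>R_0)}dt\le\varepsilon$ for some $R_0$.

Fix a unit vector $\omega\in T_oX$. Choose $\mathfrak a\ni\omega$ and positive roots with $c_j:=\alpha_j(\omega)\ge0$. In Iwasawa coordinates $x=\mathsf n\exp(y)o$, the Busemann function of the ray in direction $\omega$ is $\sigma=-\langle\omega,y\rangle$. It is convex, $|\sigma|\le r$, and $\nabla\sigma(o)=-\omega$.

Multiplication by $e^{-\frac12\sum\alpha_j(y)}$ identifies $L^2(X)$ with $L^2(dy\,d\mathsf n)$, and then
$$-\Delta=-\Delta_y+\text{const}+\sum_jD_j^*D_j,\qquad D_j=e^{\alpha_j(y)}Y_j.$$
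Here the $Y_j$ are left-invariant vector fields in the variable $\mathsf n$. In this representation, put
$$P=-i\partial_\sigma,\qquad k_\pm(\xi)=\tfrac12\big(1\pm\tanh(\xi/m)\big),\qquad\Pi_\pm=k_\pm(P),$$
where $m\ge1+\max_j|\alpha_j|$. We need three estimates.

First, $k_\pm$ is holomorphic and bounded in $|\operatorname{Im}\xi|\le m$, and $e^{-c\sigma}Pe^{c\sigma}=P-ic$. Hence $D_j\Pi_\pm=k_\pm(P-ic_j)D_j$. Since $\pm\operatorname{Im}k_\pm(\xi-ic_j)\le0$ for real $\xi$,
$$\pm\operatorname{Re}\langle i\Delta f,\Pi_\pm f\rangle=\mp\sum_j\operatorname{Im}\langle k_\pm(P-ic_j)D_jf,D_jf\rangle\ge0.\tag{10}$$

Second, Fourier inversion gives the following rule for a self-adjoint operator $Q$ and a function $k$ with Schwartz derivative:
$$\|[G,e^{i\tau Q}]\|\le L|\tau|\ \text{ for all }\tau\quad\Longrightarrow\quad\|[G,k(Q)]\|\le L\|\widehat{k'}\|_{L^1}.\tag{11}$$
The group $e^{i\tau P}$ translates along unit-speed geodesics. So (11) applies with $G=W$, $Q=P$ and $k=\sqrt{k_\pm}$, and it gives
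$$|\langle Wf,\Pi_\pm f\rangle|\le M\langle\Pi_\pm f,f\rangle+CLm^{-1}\|f\|^2.\tag{12}$$

Third, fix $\chi\in C_c^\infty(\mathbb R)$ with $0\le\chi\le1$ and $\chi(0)=1$. For $R\ge1$ and $\delta\le\min(1,\delta_0)$, put
$$w(\sigma)=\sqrt\delta\,\chi(\sigma/R),\qquad\varphi=\int_0^\sigma w^2.$$
This $\varphi$ is bounded, and $\varphi\le\delta r$. The operator $S$ in (7) equals $2wPw$. We have
$$Pw\Pi_\pm=P\Pi_\pm w+[P,w]\Pi_\pm+[w,P\Pi_\pm].$$
The last two terms have norm at most $C\sqrt\delta$. For the last one, use (11) with $Q=\sigma$, noting that $\xi k_\pm(\xi)$ is Lipschitz uniformly in $m$. Since $\pm\xi k_\pm(\xi)\ge-m$, we obtain
$$\pm\operatorname{Re}\langle Sf,\Pi_\pm f\rangle\ge-C\delta m\|f\|^2.\tag{13}$$

Now take $f=e^\varphi u$ and $E_\pm=\langle\Pi_\pm f,f\rangle$, so that $E_++E_-=\|f\|^2$. Apply (7), (10) and (13) to $e^{\Delta/j}u$, and let $j\to\infty$, which is allowed because $\varphi$ is bounded. Then apply (12). In the sense of distributions,
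$$\pm E_\pm'\ge-2ME_\pm-e(t)\|f\|^2-C'\|f\|,\qquad\int_0^1e\le C(\varepsilon+L/m+\delta m).$$
The term $C'\|f\|$ comes from $W'1_{r\le R_0}$, and $C'$ is independent of $R$.

Integrate $E_+$ backward from $t=1$ and $E_-$ forward from $t=0$. For $N=\sup_t\|f\|<\infty$ this gives
$$N^2\le e^{2M}\Big(\|f(0)\|^2+\|f(1)\|^2+2N^2\int_0^1e+2C'N\Big).$$
Choose $\varepsilon$, then $m$, then $\delta$, so that $2e^{2M}\int e\le\frac12$. Then $N$ is bounded independently of $R$. Letting $R\to\infty$ gives $\sup_t\|e^{\delta\sigma}u(t)\|<\infty$.

Finally, let $\omega$ run over an orthonormal basis and its negatives. By convexity, $\sigma(\exp_o\xi)\ge-\langle\omega,\xi\rangle$ for $\xi\in T_oX$. So the maximum of these $2n$ Busemann functions is at least $r/\sqrt n$. ∎

**Proposition 4.** *Let $\lambda,\mu>0$ and $e^{\lambda r}u(0),e^{\mu r}u(1)\in L^2$. Put $\ell(t)=(1-t)/\lambda+t/\mu$. Then $\sup_t\|e^{\rho/\ell(t)}u(t)\|<\infty$.*

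*Proof.* With $\chi$ as above, define $\phi_R(0)=0$ and $\phi_R'(y)=\delta+(1-\delta)\chi(y/R)$. Then $\phi_R(y)\le\min(y,\delta y+CR)$. By Lemma 3, for a sufficiently small fixed $\delta$, condition (6) holds for $v=u$ and every $R$. For large $R$, Lemma 2 applies with a constant independent of $R$. Let $R\to\infty$ and use Fatou's lemma. ∎

## 4. A Monge–Ampère inequality

In this section $F$ and $B$ are weights, and the nonzero solution $u$ satisfies
$$\|e^{\lambda r}u(0)\|\le Ce^{F(\lambda)}\quad(\lambda\ge0),\qquad e^{B(r)}u(1)\in L^2.\tag{14}$$
Let $\mu_*=\lim_{y\to\infty}B(y)/y\in(0,\infty]$. For $\lambda\ge0$ and $0\le\mu<\mu_*$, not both zero, put
$$\eta=\lambda+\mu,\qquad t=\mu/\eta,\qquad\Theta(\lambda,\mu)=\log\|e^{\eta\rho}u(t)\|.$$

At any such point, choose $\lambda'>0$ and $\mu'\in(0,\mu_*)$ with $\lambda/\lambda'+\mu/\mu'<1$. Proposition 4 for $(\lambda',\mu')$ shows that $e^{(\eta+\varepsilon)\rho}u(t)$ is bounded in $L^2$ near that point, for some $\varepsilon>0$. So $\Theta$ is finite and continuous. On the axes,
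$$\Theta(\lambda,0)\le F(\lambda)+C,\qquad\Theta(0,\mu)\le B^*(\mu)+C.\tag{15}$$

Put $\eta_0=\min(1,\mu_*/2)$, and let $\Omega$ be the convex set $\{\lambda\ge0,\ 0\le\mu<\mu_*,\ \eta\ge\eta_0\}$.

**Proposition 5.** *For each $\theta\in(0,1)$ there is a continuous function $\Psi$ on $\Omega$, smooth in the interior, that satisfies the bounds (15) and*
$$D^2\Psi(\zeta,\bar\zeta)\ge4\theta\,|\operatorname{Im}(\zeta_2\bar\zeta_1)|\qquad(\zeta\in\mathbb C^2).\tag{16}$$
*Equivalently, $\Psi$ is convex and $\det D^2\Psi\ge4\theta^2$.*

*Proof.* We first work with $v=e^{\Delta/j}u$ in place of $u$, on a compact set of interior parameters, with $j$ large. The constants below depend neither on $j$ nor on the compact set.

**Step 1: an identity.** Use the notation of (8) with $\varphi=\eta\rho$. Put
$$a=(\rho-\langle\rho f,f\rangle)f,\qquad\nu=\nu_1+i\nu_2=\langle h,f\rangle,\qquad\gamma=\int|\nabla\rho|^2|f|^2.$$
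Then
$$\|h\|\le C,\qquad\mathcal C\ge-C\eta,\qquad0\le1-\gamma\le\int_{r<2\delta_1}|f|^2\le Ce^{-2\delta_1\eta}.\tag{17}$$
The second bound follows from (9) and the convexity of $\rho$. The third follows from (4).

In the coordinates $(\eta,t)$ we have $\partial_\eta f=a$. Hence
$$\Theta_{\eta\eta}=2\|a\|^2,\qquad\Theta_t=s+\nu_1,\qquad s_\eta=s/\eta+2\operatorname{Re}\langle b,a\rangle,\qquad\nu_\eta=2\langle h,a\rangle.$$
The commutation relation $[\rho,S]=2i\eta|\nabla\rho|^2$ gives
$$\operatorname{Im}\langle b,a\rangle=\eta\gamma.$$

For $\zeta\in\mathbb C^2$, put $\zeta_\eta=d\eta(\zeta)=\zeta_1+\zeta_2$ and $\zeta_t=dt(\zeta)=(\zeta_2-t\zeta_\eta)/\eta$. The Hessian in the variables $(\lambda,\mu)$ is
$$D^2\Theta(\zeta,\bar\zeta)=\Theta_{\eta\eta}|\zeta_\eta|^2+2(\Theta_{\eta t}-\Theta_t/\eta)\operatorname{Re}(\zeta_t\bar\zeta_\eta)+\Theta_{tt}|\zeta_t|^2.$$
Substitute the formulas above and (8), and complete the square. In the sense of distributions,
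$$\begin{aligned}D^2\Theta(\zeta,\bar\zeta)={}&2\big\|\zeta_\eta a+\zeta_t(b+\tfrac12h)\big\|^2+(4\eta\gamma+\partial_\eta\nu_2)\operatorname{Im}(\zeta_t\bar\zeta_\eta)\\&+(\partial_\eta\nu_1-2\nu_1/\eta)\operatorname{Re}(\zeta_t\bar\zeta_\eta)+\big(\partial_t\nu_1+\mathcal C-\tfrac12\|h\|^2\big)|\zeta_t|^2.\end{aligned}\tag{18}$$
Note that $\eta\operatorname{Im}(\zeta_t\bar\zeta_\eta)=\operatorname{Im}(\zeta_2\bar\zeta_1)$.

**Step 2: the errors in logarithmic coordinates.** Fix $w\in\mathbb C^2$ and take $\zeta=(\lambda w_1,\mu w_2)$. Then
$$\zeta_\eta=\eta\big((1-t)w_1+tw_2\big),\qquad\zeta_t=t(1-t)(w_2-w_1).$$
With $\partial_1=\lambda\partial_\lambda$ and $\partial_2=\mu\partial_\mu$, we have
$$\eta\partial_\eta=\partial_1+\partial_2,\qquad t(1-t)\partial_t=(1-t)\partial_2-t\partial_1,\qquad\partial_2t=-\partial_1t=t(1-t).$$
So the terms of (18) containing derivatives of $\nu$ are sums of terms $t(1-t)\,p(t,w)\,\partial_k\nu_l$, where $p$ is polynomial in $t$ and a real quadratic form in $w$. Move $\partial_k$ to the front by the product rule. Drop the square in (18), and use (17) and $\lambda\mu=\eta^2t(1-t)$. This gives
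$$D^2\Theta(\zeta,\bar\zeta)\ge4\lambda\mu\operatorname{Im}(w_2\bar w_1)-C\eta|\zeta_t|^2+R_0+\partial_1R_1+\partial_2R_2,\tag{19}$$
where $|R_k|\le Ct(1-t)|w|^2$ for $k=0,1,2$.

**Step 3: averaging.** Choose a probability density $\psi\in C_c^\infty((0,1)^2)$ with $\theta':=\int e^{-x_1-x_2}\psi(x)\,dx\ge\theta$. Put
$$\widetilde\Theta(\lambda,\mu)=\int\Theta(e^{-x_1}\lambda,e^{-x_2}\mu)\,\psi(x)\,dx.$$
This is a convolution in $(\log\lambda,\log\mu)$. In these variables, the left side of (19) is a constant-coefficient operator applied to $\Theta$.

Convolve (19) and let $\partial_1,\partial_2$ fall on $\psi$. The dilations change $\eta$, $t$ and $1-t$ by bounded factors, so
$$D^2\widetilde\Theta(\zeta,\bar\zeta)\ge4\theta'\operatorname{Im}(\zeta_2\bar\zeta_1)-C\eta|\zeta_t|^2-Ct(1-t)|w|^2.$$
Now let $j\to\infty$. The functions $\Theta$ converge locally uniformly. So this inequality holds for $u$ itself, at all interior points and for all $\zeta$.

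**Step 4: correction.** The Hessian of $-\lambda\mu/\eta$ is $2\eta|\zeta_t|^2$. The Hessian of $-\sqrt\lambda-\sqrt\mu$ is $\frac14(\sqrt\lambda|w_1|^2+\sqrt\mu|w_2|^2)$, which is at least $\frac14\sqrt{\eta_0}\,t(1-t)|w|^2$ on $\Omega$. Hence, for large $C_2$,
$$\Psi=\widetilde\Theta-C_2\big(\lambda\mu/\eta+\sqrt\lambda+\sqrt\mu\big)$$
satisfies $D^2\Psi(\zeta,\bar\zeta)\ge4\theta'\operatorname{Im}(\zeta_2\bar\zeta_1)$. Applying this also to $\bar\zeta$ gives (16). The bounds (15) persist because $F$ and $B^*$ are nondecreasing. ∎

Write $z=\xi+i\lambda$. Let $\mathcal U(F,B,\tau)$ be the set of subharmonic functions $U\not\equiv-\infty$ on $\{\lambda>-1\}$ such that
$$U(z)\le F(\lambda_+)\ \text{ everywhere},\qquad U(z)\le-B(2\tau\xi_+)\ \text{ for }-1<\lambda\le0.$$

**Proposition 6.** *If a nonzero solution satisfies (14), then $\mathcal U(F,B,\tau)\neq\emptyset$ for every $\tau\in(0,1)$.*

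*Proof.* We use Kiselman's minimum principle [Ki]. Let $D\subset\mathbb C$ be a domain and $I$ an open interval. If a plurisubharmonic function of $(z,z')\in D\times(I+i\mathbb R)$ does not depend on $\operatorname{Im}z'$, then its infimum over $z'$ is subharmonic in $D$ or identically $-\infty$.

Take $\theta=\tau^{1/3}$ and $\mu=\operatorname{Re}z'$. The Levi form of $\Psi(\lambda,\mu)-2\theta\xi\mu$ on the vector $(2i\zeta_1,2\zeta_2)$ is
$$D^2\Psi(\zeta,\bar\zeta)-4\theta\operatorname{Im}(\zeta_2\bar\zeta_1)\ge0.$$
So the principle applies to
$$U_0(z)=\inf_{0<\mu<\mu_*}\big(\Psi(\lambda,\mu)-2\theta\xi\mu\big),\qquad\lambda>1.$$
The convex function $\Psi(\lambda,\cdot)$ has an affine minorant, so $U_0$ is finite when $\xi$ is sufficiently negative. Thus $U_0$ is subharmonic and not identically $-\infty$. Letting $\mu\to0$ gives $U_0\le F(\lambda)+C$.

For $1<\lambda\le2$ and $0<\mu<\mu_*$, we claim that
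$$\Psi(\lambda,\theta\mu)\le\theta B^*(\mu)+C.$$
For $\mu\le\eta_0$ this follows from continuity. For $\mu\ge\eta_0$ it follows from convexity along the segment from $(\lambda/(1-\theta),0)$ to $(0,\mu)$. Since $B^{**}=B$, we obtain
$$U_0\le C-\theta B(2\theta\xi)\le C-B(2\theta^2\xi)\qquad(1<\lambda\le2,\ \xi\ge0).$$
Convexity also gives $F(\theta\lambda+2)\le F(\lambda_+)+C$. Hence $U(z)=U_0(\theta z+2i)-C'$ belongs to $\mathcal U(F,B,\theta^3)$ for large $C'$. ∎

## 5. Proof of Theorem A

**Proposition 7.** *If $A(x)/x\to\infty$ and $\mathcal U(A^*,B,\tau)\neq\emptyset$, then $\tau\le T_*(A,B)$.*

*Proof.* We use the Hörmander–Bombieri theorem [Hö, §4.4]. For every subharmonic $U\not\equiv-\infty$ on a plane domain, there is a holomorphic $G\not\equiv0$ with $\iint|G|^2e^{-2U}(1+|z|^2)^{-3}<\infty$.

Apply it to $U\in\mathcal U(A^*,B,\tau)$ and divide $G$ by $(z+2i)^3$. Then
$$\iint_{\lambda>-1}|G|^2e^{-2U}\,d\xi\,d\lambda<\infty.$$
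In particular, $G$ is square integrable on every horizontal strip. By the Paley–Wiener theorem, there is $f_0\neq0$ such that $G(\cdot+i\lambda)$ is the Fourier transform of $e^{\lambda x}f_0\in L^2(\mathbb R)$ for all $\lambda>-1$.

By the second bound on $U$ and Fubini's theorem, there is $\lambda_1\in(-1,0)$ for which $f=e^{\lambda_1x}f_0$ makes the second integral in (2) finite. By the first bound and Plancherel's theorem,
$$\int|f_0(x)|^2\int_{-1}^\infty e^{2\lambda x-2A^*(\lambda_+)}d\lambda\,dx<\infty.$$
For $x\ge0$, restrict the inner integral to $[\lambda'+\lambda_1,\lambda']$ and take the supremum over $\lambda'\ge0$. This bounds it below by $|\lambda_1|e^{2\lambda_1x+2A(x)}$. So the first integral in (2) is finite too. ∎

**Proof of (a).** If both weights grow linearly, Gaussians show that $T_*=\infty$, and there is nothing to prove. Otherwise, by time reversal, we may assume $A(x)/x\to\infty$. Then $F=A^*$ is a weight, and (3) implies (14). If $u\neq0$, Propositions 6 and 7 give $\tau\le T_*$ for every $\tau<1=T$. This contradicts $T>T_*$. ∎

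**Proof of (b).** Choose $\tau>T$ and $f\neq0$ satisfying (2).

We may assume that $f$ is a Schwartz function. Indeed, take a nonzero $\psi\in C_c^\infty(-1,0)$, convolve $f$ with $\psi$, and then convolve the Fourier transform of the result with $\psi$. Both operations preserve (2), because weights are nondecreasing. Neither annihilates a nonzero function, because $\hat\psi$ is entire.

Put $\theta=\sqrt{\tau/T}>1$. Let $v$ be the free solution on $\mathbb R$ with $v(0,x)=e^{-ix^2/4T}f(\theta x)$. Then $|v(T,x)|=c|\hat f(x/2T\theta)|$, so
$$e^{A(\theta x)}v(0),\ e^{B(\theta x)}v(T)\in L^2(0,\infty).$$
As $\theta>1$, every finite linear combination $w$ of spatial translates of $v$ satisfies $e^Aw(0),e^Bw(T)\in L^2(0,\infty)$.

We can choose such a $w$ with $w(t,1)\neq0$ for all $t\in[0,T]$. By compactness, there are $x_1,\dots,x_N$ such that the vector $(v(t,x_j))_j$ never vanishes. The set of $(t,c)\in[0,T]\times\mathbb C^N$ with $\sum c_jv(t,x_j)=0$ is a manifold of real dimension $2N-1$. Its projection to $\mathbb C^N$ therefore has measure zero. Choose $c$ outside that projection, and put $w(t,x)=\sum c_jv(t,x-1+x_j)$.

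On $\{r\ge1\}$ define $u=J^{-1/2}w(t,r)$. Since $\Delta r=\partial_r\log J$,
$$\Delta u=J^{-1/2}w_{rr}+w\,\Delta J^{-1/2}.$$
So $u$ solves (1) there with $V=-J^{1/2}\Delta J^{-1/2}$. This potential is real and independent of $t$. It is bounded by Lemma 1, and it vanishes for $X=\mathbb R$.

Near $[0,T]\times\{1\}$, the function $w$ has a smooth logarithm. On $\{r\le1\}$ put
$$u=\exp\big(\chi(r)(\log w-\tfrac12\log J)\big),$$
where the cutoff $\chi$ equals $1$ near $r=1$ and is supported where the logarithm is defined. Then $u$ is smooth and has no zeros in the closed unit ball, so $V=-(i\partial_tu+\Delta u)/u$ is smooth there. The resulting potential is of type (II). Finally, (3) holds because $dx=J\,dr\,d\omega$. ∎

## 6. Proof of Theorem B

All three uniqueness statements follow from one variant of Carleman's formula for a sector.

**Lemma 8.** *Let $F,B$ be weights, and suppose that $q=\liminf_{R\to\infty}\log F(R)/\log R$ is finite (necessarily $q\ge1$). If, for some $c>0$,*
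$$B(2\tau R)\ge F\big(R\sin(\pi/q)\big)+cF(R)\quad\text{for all large }R,$$
*then $\mathcal U(F,B,\tau)=\emptyset$.*

*Proof.* Suppose $U\in\mathcal U(F,B,\tau)$. Average $U(z+z')$ against a smooth probability density supported in $\{\operatorname{Re}z'>0,\ -\frac12<\operatorname{Im}z'<0\}$. We may then assume that $U$ is smooth on the closed upper half-plane, with the same bounds there.

For $k\ge1$ and $R=e^x$, put
$$I_k(x)=\int_0^{\pi/k}U(Re^{i\vartheta})\sin k\vartheta\,d\vartheta.$$
Subharmonicity and two integrations by parts give
$$I_k''-k^2I_k\ge-k\big(U(R)+U(Re^{i\pi/k})\big)\ge k\big(B(2\tau R)-F(R\sin(\pi/k))\big).\tag{20}$$

For $k=1$ the right side is nonnegative, so $I_1\ge-CR$ for $R\ge1$. Since $U\le F(R)$ on the semicircle and $F$ grows at least linearly,
$$\int_0^\pi|U(Re^{i\vartheta})|\sin\vartheta\,d\vartheta\le4F(R)-I_1\le CF(R)$$
for large $R$. As $0\le\sin q\vartheta\le q\sin\vartheta$ on $[0,\pi/q]$, the function $I=I_q$ satisfies $|I|\le CF(R)$.

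Together with (20), this gives an $\varepsilon\in(0,1)$ such that, for all large $x$ and both signs,
$$I''-(q\pm\varepsilon)^2I\ge\tfrac c2F(e^x).$$

Take the minus sign. We have $F(e^x)\ge e^{(q-\varepsilon)x}$ for large $x$, so variation of constants gives $I\ge c'xe^{(q-\varepsilon)x}$ for large $x$. Hence $I>0$ and $I'>0$ at some large $x_1$.

The plus sign now gives $I(x)\ge I(x_1)\cosh\big((q+\varepsilon)(x-x_1)\big)$ for $x\ge x_1$. Thus $F(R)\ge c''R^{q+\varepsilon}$ for all large $R$, contradicting the definition of $q$. ∎

**Proof of (ii).** Here $F(\lambda)=A^*(\lambda)=(\lambda/\alpha)^q/q$ and $B(2\tau R)=F(2\tau\alpha\beta R)$. Put $s_p=\sin(\pi/p)=\sin(\pi/q)$.

Proposition 6 and Lemma 8 give uniqueness whenever $2T\alpha\beta>s_p$. By Theorem A(b), $T_*\le s_p/(2\alpha\beta)$.

For the reverse inequality, define $H(\vartheta)=\sin^q\vartheta$ on $[\pi/q,\pi]$. On $[0,\pi/q]$, let $H$ be the solution of $H''+q^2H=0$ that makes $H$ continuously differentiable at $\pi/q$. Then $H(0)=-s_p^q$.

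We have $(\sin^q)''+q^2\sin^q=q(q-1)\sin^{q-2}\ge0$. Variation of constants therefore gives $H\le\sin^q$ on $[0,\pi/q]$. It follows that $U_1(Re^{i\vartheta})=F(R)H(\vartheta)$ is subharmonic in the upper half-plane and satisfies $U_1\le F(\lambda)$. Moreover,
$$U_1(\xi+i\lambda)=-(1+o(1))F(s_p\xi)\qquad\text{as }\xi\to+\infty,$$
uniformly for $0<\lambda\le1$.

If $2\tau\alpha\beta<\theta s_p$ with $\theta<1$, then $U_1(\theta z+i)-C$ belongs to $\mathcal U(F,B,\tau)$ for large $C$. Proposition 7 gives $T_*\ge s_p/(2\alpha\beta)$. ∎

**Proof of (i).** Let $T=1$ and $\kappa>\frac12$, and suppose $u\neq0$. For $j=0,1$, put
$$F_j(\lambda)=\log\big(\|e^{\lambda r}u(j)\|/\|u(j)\|\big)\in[0,\infty].$$
These functions are convex, vanish at $0$, and are positive for $\lambda>0$. The hypothesis says that $e^{F_0(\kappa r)}u(1)\in L^2$, and equivalently that $e^{F_1(\kappa r)}u(0)\in L^2$.

At least one $F_j$ has $\liminf\log F_j(R)/\log R<\infty$. Indeed, if $F_0$ does not, then $F_0(\kappa y)\ge y^2-C$, and so $F_1(\mu)\le\mu^2/4+C$. By time reversal, assume that $F=F_0$ has this property. In particular $F$ is finite, so it is a weight.

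Now (14) holds with $B(y)=F(\kappa y)$. Choose $\tau<1$ with $2\tau\kappa>1$. By convexity, $B(2\tau R)\ge2\tau\kappa F(R)$. So Lemma 8 applies and contradicts Proposition 6.

For optimality, let $0<\kappa<1/(2T)$ and $A=B=\kappa x^2/2$. By (ii), $T<T_*=1/(2\kappa)$. Since $\kappa xy\le A(x)+B(y)$, the solution from Theorem A(b) makes the double integral finite. ∎

**Proof of (iii).** A nonzero solution would satisfy (14) with $F(\lambda)=R_0\lambda$ and $B(y)=\varepsilon y$, for some $R_0>0$. Here $q=1$ and $\sin(\pi/q)=0$, so Lemma 8 contradicts Proposition 6. ∎

## 7. Proof of Theorem C

By taking products $\prod_ju(t,x_j)$, it suffices to treat $n=1$. Put $L=i\partial_t+\partial_x^2$. We construct $u$ with $|Lu|\le C|u|$, and set $V=-Lu/u$ where $u\neq0$ and $V=0$ elsewhere.

The construction converts an outgoing wave into an incoming one, by a gluing in the spirit of Meshkov [Me]. We use the phases $\Phi_0=x^2/4t$ and $\Phi_1=x^2/(4(t-1))$. Both solve $\Phi_t+\Phi_x^2=0$.

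**Early and late times.** Let $v$ be a free solution whose initial datum is compactly supported and piecewise smooth, with a single singularity, a jump at $0$. Integration by parts in the solution formula shows that, for large $R$,
$$v=x^{-1}e^{i\Phi_0+\Lambda}\qquad\text{for }\tfrac18\le t\le\tfrac13,\ |x|\ge R-1,$$
with $\Lambda$, $\Lambda_t$, $x\Lambda_x$ and $\Lambda_{xx}$ bounded. Every function of this form satisfies $|Lv|\le C|v|$. Fix such an $R$ with $e^{-iR^2}\neq-1$.

We may also assume $v\neq0$ on $\{\frac16\}\times[-R,R]$. To arrange this, take a smooth bump so narrow that its free evolution has no zero on this segment, and add $c$ times the bump to the datum. Almost every small $c\in\mathbb C$ works, and the representation above persists.

Set $u=v$ for $t\le\frac16$. For $\frac16\le t\le\frac13$ and $|x|\ge R$, use the displayed formula with $\Lambda$ multiplied by a cutoff in $t$ that equals $1$ near $\frac16$ and $0$ near $\frac13$. On the reflected regions, set $u(t)=\overline{u(1-t)}$.

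**The transition.** Let $\frac13\le t\le\frac23$ and $|x|\ge R$. Choose a smooth $\chi(t)\in[0,1]$ that equals $0$ near $\frac13$ and $1$ near $\frac23$, takes the value $\frac12$ only at $t=\frac12$, and has $\chi'(\frac12)=\frac32$. Put
$$E=e^{i(\Phi_1-\Phi_0)},\qquad w=x^{-1}e^{i\Phi_0}(1-\chi+\chi E),\qquad\psi=-4i\chi(1-\chi)x^{-2}(1+E),$$
and set $u=we^\psi$. Then
$$e^{-\psi}Lu=Lw+2\psi_xw_x+(L\psi+\psi_x^2)w,$$
and $\psi$ and $L\psi+\psi_x^2$ are bounded.

The expression $xe^{-i\Phi_0}(Lw+2\psi_xw_x)$ is a polynomial in $1/x$ and $E$ with coefficients smooth in $t$. At $t=\frac12$ and $E=-1$, direct computation gives
$$xe^{-i\Phi_0}Lw=-2i\chi'-i=-4i,\qquad\psi_x=2/x,\qquad xe^{-i\Phi_0}w_x=ix.$$
So the polynomial vanishes there for every $x$, and it is $O(|t-\frac12|+|1+E|)$. On the other hand,
$$|xw|^2=(1-2\chi)^2+\chi(1-\chi)|1+E|^2\ge c\big(|t-\tfrac12|^2+|1+E|^2\big).$$
Hence $|Lu|\le C|u|$ in this region.

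**The remaining rectangle.** Our formulas define a smooth function without zeros near the boundary of $[\frac16,\frac56]\times[-R,R]$. The functions
$$(x-x_k)\pm\big((x-x_k)^2+2i(t-t_k)\big)$$
solve $Lu=0$ and have a nondegenerate zero at $(t_k,x_k)$. The two signs give opposite indices.

Prescribe $u$ by such formulas near finitely many interior points, so that the indices add up to the winding number on the boundary. Then $u$ extends smoothly, without further zeros, to the rest of the rectangle. By compactness, $|Lu|\le C|u|$ there.

For $\frac16\le t\le\frac56$, the function $u$ is smooth and $O((1+|x|)^{-1})$. At all other times it is a free solution. So $u\in C([0,1];L^2)$, and $u(0)$ and $u(1)$ are nonzero and compactly supported. ∎

## 8. Two further consequences

**Nonlinear equations.** Let $u_1,u_2\in C([0,T];H^k(X))$, with $k>n/2$, solve $\partial_tu=i(\Delta u+N(u))$. Assume that $N$ is $C^1$ in the real sense, with $N(0)=0$ and $DN(0)=0$. By Sobolev embedding, $u_1-u_2$ solves (1) with a bounded potential that tends to zero at infinity uniformly in $t$. So Theorems A(a) and B apply to $u_1-u_2$.

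**Other manifolds.** For potentials of type (II), the uniqueness proofs use only completeness, the convexity of $r$, and the bounds on $\Delta r$, $\nabla\Delta r$ and $\Delta^2r$. They therefore hold, with the same constants, on every Cartan–Hadamard manifold on which these three quantities are bounded outside a ball.
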